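# Splinters need not be F-regular

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every characteristic $p>0$ we construct a three-dimensional standard graded normal domain that is a direct summand of each of its module-finite extensions but is not weakly $F$-regular. This disproves the conjecture that splinters are $F$-regular, in the smallest possible dimension. In each dimension at least four we give examples over $\mathbb F_p$. Hence tight closure and plus closure differ for homogeneous ideals in graded rings over finite fields. We also show that the blow-up of $\mathbb P^2$ in nine very general points is globally $+$-regular, although its anticanonical divisor is not big.

## 1. Introduction

Throughout, $p$ is a prime and $q=p^e$. A Noetherian scheme $X$ is a *splinter* if $\mathcal O_X\to f_*\mathcal O_Z$ splits for every finite surjective morphism $f:Z\to X$. A ring is a splinter if its spectrum is. Projective splinters are also called *globally $+$-regular*.

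Let $I$ be an ideal in a Noetherian domain $R$ of characteristic $p$. Its *tight closure* $I^*$ consists of the elements $z$ for which some $c\ne0$ satisfies $cz^q\in I^{[q]}$ for all $q$. Its *plus closure* is $I^+=IR^+\cap R$, where $R^+$ is the absolute integral closure. One has $I\subseteq I^+\subseteq I^*$, and $I^+=I$ in a splinter. The ring is *weakly $F$-regular* if $I^*=I$ for all $I$.

### Previous results

Weakly $F$-regular rings are splinters [HH2]. The converse, for excellent or $F$-finite rings, is a long-standing conjecture; see the introduction of [DT2]. It has been proved

* for Gorenstein rings, by Hochster and Huneke [HH2];
* for $\mathbb Q$-Gorenstein rings, by Singh [Si];
* for rings with finitely generated anticanonical algebra; see Chiecchio, Enescu, Miller and Schwede [CEMS].

The global form of the conjecture predicts that projective splinters are globally $F$-regular and of Fano type [BMP+, §6]. Krah and Vial [KV] proved that proper splinters have negative Kodaira dimension and that proper splinter surfaces are rational. Their examples of splinter surfaces are all globally $F$-regular.

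The equality $I^*=I^+$ holds for parameter ideals, by Smith [Sm1]. It also holds for homogeneous ideals primary to the irrelevant ideal in two-dimensional standard graded domains over finite fields, by Brenner [Br]. Brenner and Monsky [BM] showed that it fails over a transcendental field of characteristic two. They explicitly left open whether it always holds for algebras of finite type over a finite field.

To my knowledge, all three questions have remained open. We answer them negatively in every characteristic.

### New results

**Theorem A.** *Let $k$ be an $F$-finite field of characteristic $p$. Suppose that $d\ge4$, or that $d=3$ and $k$ is not algebraic over $\mathbb F_p$. There is a standard graded normal domain $R$ of dimension $d$ over $k$, regular away from its irrelevant ideal $\mathfrak m$, with the following properties.*

1. *The rings $R$, $R_{\mathfrak m}$ and $\widehat{R_{\mathfrak m}}$ are splinters.*
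2. *There are a homogeneous irreducible $\mathfrak m$-primary ideal $I$ and a homogeneous element $z\notin I$ such that $\mathfrak m z^q\subseteq I^{[q]}$ for all $q$. Thus $I^+=I\ne I^*$, and none of these three rings is weakly $F$-regular.*
3. *The $F$-signature of $R_{\mathfrak m}$ is zero.*

In particular, one may take $k=\mathbb F_p$ and $d=4$.

Dimension three is optimal. An $F$-finite local splinter of dimension at most two has rational singularities [Sm1, Sm2]. It is therefore $\mathbb Q$-Gorenstein [Li], and so $F$-regular [Si].

**Theorem B.** *The following smooth projective varieties are splinters whose anticanonical divisors are not big. They are neither globally $F$-regular nor of Fano type.*

1. *The blow-up of $\mathbb P^2$ in nine very general points, over an uncountable algebraically closed field of characteristic $p$.*
2. *The blow-up of $\mathbb P^2\times\mathbb P^1$, over $\mathbb F_p$, along the three disjoint smooth rational curves*
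$$\Gamma_i:\quad x_i=0,\qquad t_0\,x_{i+1}^3=t_1\,x_{i+2}^2(x_{i+1}+x_{i+2})\qquad(i\in\mathbb Z/3).\tag{1}$$

### Method

As in the approach of Aberbach and Enescu [AE] to the $F$-signature, splitting is governed by one element, the socle generator $u$ of the injective hull $E$ of the residue field. In a graded ring $u$ has degree zero, and its behaviour under all powers of Frobenius is visible in a single finite length submodule of $E$.

We construct rings in which $u$ comes from an étale $\mathbb Z/p$-cover of an anticanonical curve. For degree reasons, $\mathfrak m$ kills every Frobenius power of $u$. The uniformity theorem of [AE] then gives an ideal that is not tightly closed (§7). On the other hand, a finite extension can kill $u$ only if a further finite extension trivializes the étale cover. We show that this never happens (§§3–5).

Step 1 of Proposition 3.1 adapts Totaro's argument on disjoint divisors [To]; see also [BPS]. The relation between connectedness and formal functions in §4 follows ideas of Hironaka–Matsumura [HM] and Bădescu–Schneider [BS]. It lets us treat extensions that are not graded.

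### Results we use

**(F1)** A finite map $R\to S$ splits if and only if evaluation at $1$, $\operatorname{Hom}_R(S,R)\to R$, is surjective. So the splinter property of a ring is local and descends along faithfully flat maps. For an excellent domain, it suffices to test finite extensions that are normal domains. Regular rings of characteristic $p$ are splinters [Ho]. The completion of an excellent local splinter is a splinter [DT1].

**(F2)** Let $R$ be complete local, and let $u$ generate the socle of the injective hull $E$ of its residue field. By Matlis duality, a finite map $R\to S$ splits if and only if $1\otimes u\ne0$ in $S\otimes_RE$.

**(F3)** If $(R,\mathfrak m)$ is an excellent local domain of characteristic $p$, then $H^i_{\mathfrak m}(R^+)=0$ for $i<\dim R$ [HH1].

**(F4)** Let $R$ be a reduced Noetherian $\mathbb N$-graded ring with $R_0$ an $F$-finite field. Let $E$ be the injective hull of $R/R_{>0}$, with socle generator $u$. Write $F^e(-)$ for base change along the $e$-th Frobenius. There is a finite length submodule $E'\subseteq E$ containing $u$ such that, for every $e$, the element $1\otimes u$ has the same annihilator in $F^e(E')$ as in $F^e(E)$. This is [AE, Theorem 2.2], which rests on a degree bound of Lyubeznik and Smith [LS].

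## 2. The surfaces

**Definition 2.1.** Let $k$ be algebraically closed of characteristic $p$. An *admissible pair* $(X,D)$ consists of a smooth projective rational surface $X$ over $k$ and a reduced connected divisor $D\in|-K_X|$ such that:

* **(a)** $D\cdot C=0$ for every irreducible component $C$ of $D$;
* **(b)** $\mathcal O_X(D)|_D$ has infinite order in $\operatorname{Pic}D$;
* **(c)** every curve in $X$ meets $D$;
* **(d)** there is a connected étale $\mathbb Z/p$-torsor $D'\to D$.

By (a), $D$ is nef and $D^2=0$.

**Example 2.2.** Let $P_1,\dots,P_9$ lie on an ordinary smooth plane cubic. Suppose that these points and the hyperplane class are linearly independent in the Picard group of the cubic. Let $X$ be the blow-up of the points, and $D$ the strict transform of the cubic.

Then $D^2=0$, which gives (a). The map $\operatorname{Pic}X\to\operatorname{Pic}D$ is injective, which gives (b) and (c). Ordinarity gives (d).

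Nine very general points satisfy these hypotheses. Indeed, ordinarity is a nonempty open condition, and any given nontrivial linear relation is destroyed by moving one of the points along the cubic.

We also need an example over $\mathbb F_p(t)$. Let $K$ be a field containing an element $t$ transcendental over $\mathbb F_p$. For $i\in\mathbb Z/3$, let $\ell_i=\{x_i=0\}\subset\mathbb P^2_K$, with coordinate $\lambda=x_{i+1}/x_{i+2}$. Let $X_t$ be the blow-up of $\mathbb P^2_K$ along the subscheme given on each of the three lines by
$$\lambda^3-t\lambda-t=0.\tag{2}$$
Let $D_t$ be the strict transform of the triangle $\Delta=\ell_0+\ell_1+\ell_2$.

**Lemma 2.3.** *The pair $(X_t,D_t)$ is admissible over $\overline K$.*

*Proof.* We work over $\overline K$. The polynomial (2) is Eisenstein at $t$ over $\mathbb F_p[t]$ and has nonzero derivative. So it has three distinct nonzero roots. Each has value $1/3$ under a fixed extension $v$ of the $t$-adic valuation to $\overline{\mathbb F_p(t)}$.

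We are therefore blowing up nine distinct smooth points $P$ of $\Delta$, three on each line. Write $\lambda_P$ for their coordinates and $e_P$ for the exceptional curves. We have $D_t\cong\Delta$ and $D_t\sim-K_{X_t}$, and (a) holds. A cycle of $3p$ projective lines gives the cover in (d).

Let $H$ be the pullback of a line. We claim that if $nH-\sum m_Pe_P$ restricts trivially to $D_t$, then $n=0$.

In that case $\mathcal O_\Delta(n)$ has a rational section that is invertible at the nodes and has divisor $\sum m_PP$. Thus $\sum_{P\in\ell_i}m_P=n$ for each $i$, and on $\ell_i$ the section equals
$$c_i\prod_{P\in\ell_i}(x_{i+1}-\lambda_Px_{i+2})^{m_P},\qquad c_i\ne0.$$
Comparing these expressions at $\ell_{i-1}\cap\ell_i$ gives
$$c_i=c_{i-1}\prod_{P\in\ell_{i-1}}(-\lambda_P)^{m_P}.$$
Hence $\prod_P(-\lambda_P)^{m_P}=1$. Applying $v$ gives $n=0$, as claimed.

The coefficient of $H$ in $D_t$ is $3$, so the claim proves (b). It also shows that an irreducible curve disjoint from $D_t$ must be some $e_P$. Every $e_P$ meets $D_t$, so (c) holds. ∎

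In §§3–5 we fix an admissible pair $(X,D)$ over an algebraically closed field $k$, and a cover $D'\to D$ as in (d). Let $\sigma$ generate its Galois group.

## 3. A connectedness theorem

**Proposition 3.1.** *Let $f:Z\to X$ be finite and surjective, with $Z$ normal and integral. Then $Z\times_XD'$ is connected.*

*Proof.* We may replace $Z$ by a further finite cover, so assume that $k(Z)/k(X)$ is a normal field extension. The map from $Z$ to the normalization of $X$ in the maximal separable subextension is a universal homeomorphism. We may therefore assume that $k(Z)/k(X)$ is Galois, with group $G$.

The map $f$ is flat, since $Z$ is Cohen–Macaulay and $X$ is regular. Put $D_Z=f^*D$, and write
$$D_Z=D_1+\dots+D_r$$
for its decomposition into connected components. Each $D_i$ is an effective Cartier divisor, finite and flat over $D$. It surjects onto $D$ because $D$ is connected. The group $G$ is transitive on the fibres of $f$, so it permutes the $D_i$ transitively.

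*Step 1: $r\le2$.*

By (a) and the projection formula, $D_i^2=D_i\cdot f^*D=0$. Hence $(D_i-D_j)^2=0$. If $H$ is ample on $X$, transitivity gives $(D_i-D_j)\cdot f^*H=0$. The Hodge index theorem, applied on a resolution of $Z$, shows that the $D_i$ are all numerically equivalent.

Suppose that $r\ge3$. Since $Z$ is normal and projective, $(\operatorname{Pic}^0_Z)_{\rm red}$ is an abelian variety. Every numerically trivial line bundle has a positive power in it [Kl, §§5–6]. Let $P$ be the reduced identity component of the kernel of
$$(\operatorname{Pic}^0_Z)_{\rm red}\longrightarrow\prod_C\operatorname{Pic}^0_{C^\nu},$$
where $C^\nu$ runs over the normalizations of the reduced irreducible components of $D_3$. The bundle $\mathcal O_Z(D_1-D_2)$ is numerically trivial, and it is trivial on $D_3$. So
$$\mathcal M=\mathcal O_Z(nD_1-nD_2)$$
lies in $P(k)$ for some $n>0$.

The normalized universal bundle on $Z\times P$ defines a morphism $a:Z\to P^\vee$ to the dual abelian variety. Every member of $P(k)$ is the pullback under $a$ of a line bundle on $P^\vee$. On $C^\nu\times P$, the universal bundle is trivial on each $C^\nu\times\{b\}$. By the seesaw theorem it is pulled back from $P$, so $a$ is constant on $C$.

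Let $\Theta$ be ample on $P^\vee$. We obtain
$$a^*\Theta\cdot D_1=a^*\Theta\cdot D_3=0.$$
Thus $a$ maps the connected curve $D_1$ set-theoretically to a point. It follows that $\mathcal M$ is trivial on a neighbourhood of $D_1$.

But $\mathcal M|_{D_1}$ is the pullback of $\mathcal O_X(nD)|_D$. Taking the norm along the finite flat map $D_1\to D$ shows that $\mathcal O_X(D)|_D$ has finite order. This contradicts (b).

*Step 2: $G$ is generated by the stabilizers of the closed points of $D_Z$.*

These stabilizers generate a normal subgroup $N$. The group $G/N$ acts freely on the closed points of $Z/N$ lying over $D$. So $Z/N\to X$ is étale over a neighbourhood of $D$. By (c), its branch locus contains no curve. By purity of the branch locus, it is étale everywhere. A smooth projective rational surface is simply connected, so $N=G$.

*Step 3: conclusion.*

If $r=2$, the stabilizer of any point of $D_Z$ preserves both components. By Step 2, so does $G$. This contradicts transitivity, so $D_Z$ is connected.

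Suppose that the $\mathbb Z/p$-torsor $D_Z\times_DD'\to D_Z$ is disconnected. Since $p$ is prime, it is trivial, and there is a $D$-morphism $s:D_Z\to D'$.

For $g\in G$, connectedness of $D_Z$ gives $s\circ g=\sigma^i\circ s$ for some $i$. If $g$ fixes a closed point of $D_Z$, then $\sigma^i=1$. By Step 2, $s\circ g=s$ for all $g\in G$. The image of $s$ therefore contains exactly one point over each closed point of $D$.

However, $s$ is finite and flat, because $D_Z\to D$ is finite and flat and $D'\to D$ is finite étale. Its image is open and closed, so it is all of $D'$. This is a contradiction. ∎

## 4. Algebraic formal functions

Fix an ample line bundle $L$ on $X$ whose section ring
$$R=\bigoplus_{n\ge0}H^0(X,L^n)$$
is standard graded. It is a three-dimensional normal domain, regular away from $\mathfrak m=R_{>0}$. The same is true of its completion $\widehat R=\prod_{n\geq0}R_n$.

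For $j\ge1$, the torsor $D'\to D$ extends uniquely to an étale $\mathbb Z/p$-torsor $D'_j$ over the thickening $jD$. Define
$$A_n=\varprojlim_jH^0(D'_j,L^n),\qquad A=\bigoplus_{n\ge0}A_n,\qquad \widehat A=\prod_{n\ge0}A_n.$$
There are natural ring maps $R\to A$ and $\widehat R\to\widehat A$. The automorphism $\sigma$ acts on $\widehat A$ and fixes the image of $\widehat R$.

We will use the following local description. For a nonzero homogeneous $r\in\mathfrak m$, let $X_r=\operatorname{Spec}O_r$ be the corresponding affine open set of $X$, and put
$$O'_r=\varprojlim_j\Gamma(D'_j\times_XX_r,\mathcal O).$$
This ring is finite étale over the completion of $O_r$ along $D$. So it is regular, Noetherian and flat over $O_r$. Its maximal ideals correspond to the closed points $x'\in D'$ over $X_r$. Its completed local ring at $x'$ is $\widehat{\mathcal O}_{X,x}$, where $x$ is the image of $x'$.

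**Lemma 4.1.** *The rings $A$ and $\widehat A$ are domains, containing $R$ and $\widehat R$ respectively.*

*Proof.* An element $h\in A_n$ has a germ in $L^n\otimes\widehat{\mathcal O}_{X,x}$ at each closed point $x'\in D'$. Each $O'_r$ is a finite product of Noetherian domains, and such a domain embeds in each of its completed local rings. So vanishing of the germ is a locally constant condition on $x'$.

Since $D'$ is connected, a nonzero $h$ has nonzero germ at every closed point. Hence $A$ is a domain. A nonzero element of $R_n$ has nonzero germs, so $R\subseteq A$. The assertions for $\widehat A$ follow by taking terms of lowest degree. ∎

**Lemma 4.2.** *If $h\in A_n$ is algebraic over $\operatorname{Frac}R$, then $h\in R_n$.*

*Proof.* Take a nontrivial homogeneous polynomial relation for $h$ over $R$, with leading coefficient $a\ne0$. Then $ah$ is integral over $R$. So $R'=R[ah]\subseteq A$ is a graded domain, finite over $R$. Let $Z$ be the normalization of $\operatorname{Proj}R'$, and let $f:Z\to X$ be the induced finite surjection. We show that $f$ has degree one.

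The inclusion $R'\subseteq A$ gives $O_r$-algebra maps $(R'[1/r])_0\to O'_r$. Tensoring with $k(X)$ gives maps from $k(Z)$ to the total quotient ring of $O'_r$. Since $O'_r$ is normal, these restrict to maps
$$\Gamma(f^{-1}X_r,\mathcal O_Z)\longrightarrow O'_r.$$
They are compatible as $r$ varies. Reducing modulo the ideal of $D$ gives an $X$-morphism $s:D'\to Z$.

Let $x'\in D'$ be a closed point, with images $z=s(x')\in Z$ and $x\in X$. The maps above give local homomorphisms
$$\widehat{\mathcal O}_{X,x}\longrightarrow\widehat{\mathcal O}_{Z,z}\longrightarrow\widehat{\mathcal O}_{X,x}$$
whose composite is the identity. The middle ring is a two-dimensional domain, because $Z$ is normal and excellent. The second map is surjective, so by dimension it is an isomorphism. Thus $f$ is étale at $z$.

It follows that the section $(s,\mathrm{id}):D'\to Z\times_XD'$ is an open and closed immersion. By Proposition 3.1 it is an isomorphism. Since $f$ is flat, $\deg f=1$.

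Consequently $bh=b'$ for some homogeneous $b,b'\in R$ with $b\ne0$. At every closed point $x\in D$, the rational section $b'/b$ of $L^n$ lies in $L^n\otimes\widehat{\mathcal O}_{X,x}$. By faithful flatness of completion it is regular at $x$. Its divisor of poles is therefore disjoint from $D$, and so it is zero by (c). Hence $h=b'/b\in R_n$. ∎

**Proposition 4.3.** *Every element of $\widehat A$ that is algebraic over $\operatorname{Frac}\widehat R$ belongs to $\widehat R$.*

*Proof.* Let $g\neq0$ satisfy $\sum a_ig^i=0$, with $a_i\in\widehat R$ not all zero. Write $\operatorname{in}(-)$ for the nonzero term of lowest degree. Summing over the indices $i$ for which $a_ig^i$ has least order gives a nontrivial relation
$$\sum_i\operatorname{in}(a_i)\operatorname{in}(g)^i=0.$$
By Lemma 4.2, $\operatorname{in}(g)\in R$. The element $g-\operatorname{in}(g)$ is again algebraic. By induction, every homogeneous component of $g$ lies in $R$. ∎

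## 5. The cone is a splinter

Let $U$ be the punctured spectrum of $\widehat R$. It is a regular scheme of dimension two, with a natural flat morphism $\rho:U\to X$. For a coherent sheaf $\mathcal G$ on $X$, flat base change from the punctured cone gives
$$H^i(U,\rho^*\mathcal G)=\widehat R\otimes_R\bigoplus_{n\in\mathbb Z}H^i(X,\mathcal G\otimes L^n).\tag{3}$$

The sheaf $\mathcal O_{D'_j}$ has a filtration with quotients $\mathcal O_X(-iD)|_{D'}$ for $0\le i<j$. By (a), these have degree zero on each component of the reduced curve $D'$. So $H^0(D'_j,L^n)=0$ for $n<0$, and $\bigoplus_{n\in\mathbb Z}H^0(D'_j,L^n)$ is a finite $R$-module. Put $U'_j=U\times_XD'_j$. Then (3) gives
$$\Gamma(U'_j,\mathcal O)=\prod_{n\ge0}H^0(D'_j,L^n),\qquad \varprojlim_j\Gamma(U'_j,\mathcal O)=\widehat A.\tag{4}$$
In the same way, $\Gamma(U\times_XD,\mathcal O)$ is a finite $\widehat R$-module.

For a module-finite extension $\widehat R\subseteq S$ with $S$ a normal domain, write
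$$U_S=U\times_{\operatorname{Spec}\widehat R}\operatorname{Spec}S,\qquad D_S=U_S\times_XD.$$
The sheaf $\mathcal S$ defined by $S$ on $U$ is locally free, since $S$ is normal and $U$ is regular of dimension two. In particular, $U_S\to X$ is flat.

**Proposition 5.1.** *For every such $S$, the torsor $D_S\times_DD'\to D_S$ is nontrivial.*

*Proof.* For a finite $\widehat R$-module $M$, put
$$\mathcal H(M)=\varprojlim_j\Gamma(U'_j,M\otimes_{\widehat R}\mathcal O_{U'_j}).$$
This is an $\widehat R$-linear functor. By (4) there is a natural map $M\otimes_{\widehat R}\widehat A\to\mathcal H(M)$, which is an isomorphism when $M$ is free.

Choose a free submodule $M=\bigoplus\widehat Rb_i\subseteq S$ and a nonzero $c\in\widehat R$ with $cS\subseteq M$. The inclusion $M\to S$ and the map $c:S\to M$ compose to multiplication by $c$ in both orders. So any $\widehat R$-linear functor sends the inclusion to a map that becomes an isomorphism after inverting $c$. We obtain a $\sigma$-equivariant ring isomorphism
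$$\mathcal H(S)[1/c]\;\cong\; S\otimes_{\widehat R}\widehat A[1/c]\;=\;\bigoplus_i\widehat A[1/c]\,b_i.\tag{5}$$

Suppose that the torsor is trivial. The characteristic function of a section is an idempotent on $U_S\times_XD'$. The schemes $U_S\times_XD'_j$ all have the same underlying space, so it defines an idempotent $\varepsilon\in\mathcal H(S)$ with
$$\varepsilon+\sigma\varepsilon+\dots+\sigma^{p-1}\varepsilon=1.\tag{6}$$

Write the image of $\varepsilon$ in (5) as $\sum\varepsilon_ib_i$. Put $K=\operatorname{Frac}\widehat R$ and $Q=\operatorname{Frac}\widehat A$. This image is an idempotent of $\operatorname{Frac}(S)\otimes_KQ$.

The algebra $\operatorname{Frac}(S)\otimes_K\overline K$ is a product of Artinian local algebras with residue field $\overline K$. It acquires no new idempotents over $\overline Q$. Hence each coordinate $\varepsilon_i\in\widehat A[1/c]$ is algebraic over $K$. By Proposition 4.3, $\varepsilon_i\in\widehat R[1/c]$.

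The image of $\varepsilon$ is therefore fixed by $\sigma$. Now (6) gives $1=p\varepsilon=0$ in the nonzero ring (5), a contradiction. ∎

Let $\eta\in H^1(D,\mathcal O_D)$ be the image of the class of $D'$ under $H^1_{\text{ét}}(D,\mathbb Z/p)\to H^1(D,\mathcal O_D)$.

**Corollary 5.2.** *For every such $S$, the pullback $\eta_S\in H^1(D_S,\mathcal O)$ is nonzero.*

*Proof.* The scheme $U$ is quasi-affine, so there is a surjection $\mathcal O_U^m\to\mathcal S^\vee$. Its dual embeds $\mathcal S$ as a subbundle of $\mathcal O_U^m$. Therefore
$$\Gamma(D_S,\mathcal O)\subseteq\Gamma(U\times_XD,\mathcal O)^m,$$
and $\Gamma(D_S,\mathcal O)$ is a finite $\widehat R$-algebra. It is thus a product of complete local rings with residue field $k$.

By Hensel's lemma, $y\mapsto y^p-y$ is surjective on this algebra. The Artin–Schreier sequence then shows that $H^1_{\text{ét}}(D_S,\mathbb Z/p)\to H^1(D_S,\mathcal O)$ is injective. Apply Proposition 5.1. ∎

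**Theorem 5.3.** *The rings $\widehat R$ and $R$ are splinters.*

*Proof.* Since $R$ is regular away from $\mathfrak m$, it suffices by (F1) to treat $\widehat R$.

Let $J\subset R$ be the homogeneous ideal of $D$. Since $\mathcal O_X(-D)\cong\omega_X$, Serre duality identifies
$$E:=H^3_{\mathfrak m}(J)=\bigoplus_{n\in\mathbb Z}H^2(X,\omega_X\otimes L^n)$$
with the graded $k$-dual of $R$. So $E$ is the injective hull of $k$, over both $R$ and $\widehat R$. Its socle is $E_0=H^2(X,\mathcal O_X(-D))$.

Let $u\in E_0$ be the image of $\eta$ under the connecting map of
$$0\to\mathcal O_X(-D)\to\mathcal O_X\to\mathcal O_D\to0.$$
By (F1) and (F2), it suffices to prove that $1\otimes u\ne0$ in $S\otimes E$ for every normal domain $S$ that is a module-finite extension of $\widehat R$.

Top local cohomology commutes with tensor products, so
$$S\otimes E=H^3_{\mathfrak m}(S\otimes_RJ)=H^2(U_S,\mathcal O(-D_S)).$$
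In the exact sequence
$$H^1(U_S,\mathcal O)\to H^1(D_S,\mathcal O)\to H^2(U_S,\mathcal O(-D_S)),$$
the class $\eta_S$ maps to $1\otimes u$.

Suppose that $1\otimes u=0$. Then $\eta_S$ is the restriction of a class $\xi\in H^1(U_S,\mathcal O)=H^2_{\mathfrak m}(S)$. By (F3), there is a module-finite extension $S\subseteq S'$, with $S'$ a normal domain, in which $\xi$ becomes zero. Then $\eta_{S'}=0$, which contradicts Corollary 5.2. ∎

Lemma 2.3 and descent from $\overline K$ now give the following.

**Corollary 5.4.** *Let $K$ be any field containing $\mathbb F_p(t)$. Every standard graded section ring of an ample line bundle on the $K$-surface $X_t$ is a splinter.*

## 6. Examples over finite fields

The curve $\Gamma_i$ in (1) is the graph of a morphism $\ell_i\to\mathbb P^1$, so it is smooth and rational. At a point of $\Gamma_i\cap\Gamma_{i+1}$ we would have $x_i=x_{i+1}=0$. The two equations would then force $t_1=t_0=0$. So the three curves are disjoint.

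Let $k$ be any field of characteristic $p$, and let $d\ge4$. Put
$$B=\mathbb P^1\times\mathbb P^{d-4},\qquad W=\mathbb P^2\times B.$$
Let $\beta:Y\to W$ be the blow-up of $(\Gamma_0\cup\Gamma_1\cup\Gamma_2)\times\mathbb P^{d-4}$, and let $\pi:Y\to B$ be the projection. Then $Y$ is smooth and projective of dimension $d-1$. The generic fibre of $\pi$ is the surface $X_t$ over $k(B)$, with $t=t_1/t_0$.

**Lemma 6.1.** *Assume that $k$ is algebraically closed. For every effective divisor $T$ on $B$, there are $e>0$ and an $\mathcal O_Y$-linear map*
$$\varphi:F^e_*\mathcal O_Y(\pi^*T)\to\mathcal O_Y\qquad\text{with }\varphi(1)=1.$$

*Proof.* On a smooth variety, the $p^{-e}$-linear maps of the function field correspond to rational sections of $\omega^{1-q}$. Such a map sends $F^e_*\mathcal O(C)$ into $\mathcal O$ exactly when the divisor of its section is at least $C$; see [BK, §§1.3–1.4].

Let $\varphi_0$ be the standard toric splitting of $W$. On Laurent monomials it sends $c\chi^w$ to $c^{1/q}\chi^{w/q}$ if $q$ divides $w$, and to zero otherwise. Its divisor is
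$$(q-1)(\Delta\times B+\mathbb P^2\times\partial B),$$
where $\partial B$ is the toric boundary of $B$.

Let $a$ be a multihomogeneous equation of $T$, scaled so that some monomial $\nu$ has coefficient $1$ in $a$. Choose $q$ with $\operatorname{div}\nu\le(q-1)\partial B$, and put
$$\varphi(y)=\varphi_0(ay/\nu).$$
The divisor of $\varphi$ on $W$ is at least $(q-1)(\Delta\times B)+\mathbb P^2\times T$. In particular, $\varphi(1)$ is a global function on $W$, hence a constant. It equals $1$ because the Laurent polynomial $a/\nu$ has constant term $1$.

We have $K_Y=\beta^*K_W+\operatorname{Exc}$, where $\operatorname{Exc}$ is the exceptional divisor. So the divisor of $\varphi$ on $Y$ is at least
$$(q-1)\bigl(\beta^*(\Delta\times B)-\operatorname{Exc}\bigr)+\pi^*T.$$
The centre of $\beta$ lies in $\Delta\times B$, so this divisor is at least $\pi^*T$. ∎

Choose an ample line bundle $L$ on $Y$ such that the section rings
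$$R=\bigoplus_{n\ge0}H^0(Y,L^n),\qquad R_{\rm gen}=\bigoplus_{n\ge0}H^0(X_t,L^n|_{X_t})$$
are standard graded over $k$ and $k(B)$ respectively. Any sufficiently divisible power of an ample bundle will do.

**Theorem 6.2.** *The ring $R$ is a splinter.*

*Proof.* By (F1) we may assume that $k$ is algebraically closed. Let $R\subseteq S$ be a module-finite extension. The map $R_{\rm gen}\to S\otimes_RR_{\rm gen}$ is finite and surjective on spectra, so it splits by Corollary 5.4. This gives an $R$-linear map
$$\theta:S\to R_{\rm gen},\qquad\theta(1)=1.$$

As $T$ runs over the effective divisors on $B$, the ring $R_{\rm gen}$ is the directed union of the $R$-modules
$$R(T)=\bigoplus_{n\ge0}H^0(Y,L^n(\pi^*T)).$$
Since $S$ is a finite $R$-module, $\theta(S)\subseteq R(T)$ for some $T$.

Take $\varphi$ as in Lemma 6.1. Define $\Phi:R(T)\to R$ to be the map induced by $\varphi\otimes L^n$ in degree $qn$, and zero in degrees not divisible by $q$. Then $\Phi(1)=1$, and $\Phi(r^qy)=r\Phi(y)$ for $r\in R$ and $y\in R(T)$. Therefore
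$$s\longmapsto\Phi(\theta(s^q))$$
is an $R$-linear retraction $S\to R$. ∎

## 7. Failure of F-regularity

Let $V$ be the surface of an admissible pair, or $X_t$, or $Y$. For every ample line bundle $L$ on $V$ we have
$$H^0(V,\omega_V^{-m}\otimes L^{-n})=0\qquad(m\ge0,\ n>0).\tag{7}$$
For the surfaces, the bundle in (7) has negative intersection with the nef divisor $D$. For $Y$, a nonzero section would restrict to a nonzero section on the generic fibre $X_t$.

**Proof of Theorem A.** If $d=3$, choose $t\in k$ transcendental over $\mathbb F_p$, let $V=X_t$, and take a section ring $R$ as in Corollary 5.4. If $d\ge4$, let $V=Y$ and take $R$ as in Theorem 6.2. In both cases $R$ is a standard graded normal domain of dimension $d$, regular away from $\mathfrak m$, and it is a splinter. Together with (F1), this proves assertion 1.

Let $L$ be the chosen polarization, and put $\omega_R=\bigoplus_nH^0(V,\omega_V\otimes L^n)$. The injective hull of $k$ is $E=H^d_{\mathfrak m}(\omega_R)$, and its socle generator $u$ has degree zero. Grade $F^e(E)$ by $\deg(r\otimes y)=\deg r+q\deg y$. Top local cohomology commutes with Frobenius base change, so
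$$F^e(E)=H^d_{\mathfrak m}(F^e(\omega_R))=\bigoplus_{n\in\mathbb Z}H^{d-1}(V,\omega_V^q\otimes L^n).$$
The piece of degree $n$ is dual to $H^0(V,\omega_V^{1-q}\otimes L^{-n})$. By (7), it vanishes for $n>0$. Hence
$$\mathfrak m\,(1\otimes u)=0\quad\text{in }F^e(E)\text{ for all }e.\tag{8}$$

By (F4), there is one finite length submodule $E'\subseteq E$ for which (8) holds in $F^e(E')$ for all $e$. Choose $N\geq 1$ with $\mathfrak m^NE'=0$.

We next choose the ideal. By (F3), the splinter $R$ is Cohen–Macaulay. Embed a shift of $\omega_R$ as a homogeneous ideal $J\subseteq\mathfrak m^N$. Then $R/J$ is Gorenstein of dimension $d-1$ [BH, Proposition 3.3.18]. Add to $J$ a homogeneous system of parameters for $R/J$ of degrees at least $N$. The result is a homogeneous irreducible $\mathfrak m$-primary ideal $I\subseteq\mathfrak m^N$.

Now
$$E'\subseteq(0:_EI)\cong R/I,$$
and $u$ corresponds to a homogeneous socle generator $z$ of $R/I$. Mapping $F^e(E')$ to $F^e(R/I)=R/I^{[q]}$ gives
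$$\mathfrak m z^q\subseteq I^{[q]}\quad\text{for all }q.$$
Thus $z\in I^*\setminus I$, whereas $I^+=I$ because $R$ is a splinter. The same ideal and element work after localization and completion. This proves assertion 2.

Finally, let $a_q$ be the maximal rank of a free summand of $R_{\mathfrak m}^{1/q}$. Then $a_q/[k:k^q]$ is the length of the submodule of $F^e(E)$ generated by $1\otimes u$ [AE, §1]. By (8), this length is at most one. So the $F$-signature $\lim_q a_q/([k:k^q]\,q^d)$ is zero. ∎

**Proof of Theorem B.** Let $V$ be either variety. It has a section ring $R=\bigoplus_{n\ge0} H^0(V,L^n)$ that is a splinter. In the first case this follows from Example 2.2 and Theorem 5.3, and in the second from Theorem 6.2.

Let $f:Z\to V$ be finite and surjective. We may assume that $Z$ is integral. Then $\bigoplus_{n\ge0}H^0(Z,f^*L^n)$ is a finite graded extension of $R$, so it has an $R$-linear retraction onto $R$. The degree-zero component of this retraction is again a retraction. Passing to sheaves splits $\mathcal O_V\to f_*\mathcal O_Z$. Hence $V$ is a splinter.

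By (7) and Kodaira's lemma, $-K_V$ is not big. So $V$ is not of Fano type. For an effective ample divisor $H$, (7) also gives
$$\operatorname{Hom}(F^e_*\mathcal O_V(H),\mathcal O_V)\cong H^0(V,\omega_V^{1-q}(-H))=0$$
for all $e$. So $V$ is not globally $F$-regular. ∎

Our rings are neither weakly nor strongly $F$-regular, so they do not decide whether those two notions agree.
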